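# Packing and recurrence for Lagrangian surfaces other than tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Lagrangian surface is integral if every surface with boundary on it has integer symplectic area. This article shows that a ball in $\mathbb R^4$ contains only finitely many pairwise disjoint integral Lagrangian surfaces other than tori, and that their maximal number has the order of the volume. Similar bounds hold in closed 4-manifolds with $b^+=1$ and trivial first homology. As a consequence, Lagrangian Poincaré recurrence holds for these surfaces, and any two monotone Lagrangian surfaces of negative Euler characteristic in $\mathbb{CP}^2$ intersect. The case of tori is not settled.

## 1 Introduction

This article bounds the number of disjoint Lagrangian surfaces of a prescribed size in a symplectic 4-manifold. Lagrangian surfaces are always closed, connected and embedded. They have no volume, so their size is fixed by an arithmetic condition.

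**Definition 1.1** A Lagrangian surface $N\subset (X,\omega)$ is *integral* if $\omega$ takes integer values on $H_2(X,N;\mathbb Z)$. It is *monotone* if $\omega$ is a positive multiple of the Maslov class on this group.

Two problems supply the motivation.

The first is the integral packing problem: how many pairwise disjoint integral Lagrangians fit in a given compact or bounded symplectic manifold? Hind and Kerman [HK] posed it for tori, and Hicks and Mak [HM] state it for general Lagrangians. Hind and Kerman showed that every integral torus meets the Clifford torus in the product of two spheres of area 2. Faisal [F] has further results on tori. I know of no earlier proof that the number is finite in a large ball for any type of surface that occurs there.

The second is the Lagrangian Poincaré recurrence conjecture of Ginzburg and Viterbo (see [GG]). It asks that, for a compactly supported Hamiltonian diffeomorphism $\phi$, infinitely many iterates $\phi^n(N)$ meet $N$, with a density controlled by the size of $N$. Ginzburg and Gürel [GG] proved this for certain pseudo-rotations. Polterovich and Shelukhin [PS] proved it for certain tori in a product of a large and a small sphere. In general it fails for tori, by Broćić and Shelukhin [BS] in higher dimensions and Schmitz [Sc] in dimension four.

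The theorems below treat the surfaces that are not tori. There are many of these: Givental [Gi] embedded each nonorientable surface with $\chi=-4,-8,\dots$ in $\mathbb R^4$ as a Lagrangian. Let $B^4(c)$ be the open ball $\{\pi|z|^2<c\}$, and let $\mathbb{CP}^2(c)$ be the projective plane whose lines have area $c$.

**Theorem A.1**

- *Let $c$ be a positive integer. If $\mathbb{CP}^2(c)$ contains $r\ge1$ pairwise disjoint integral Lagrangian surfaces with $\chi<0$, then $c\geq 6$ and $r\le 2(c-6)^2+1$.*
- *For any real $c>0$, a family of pairwise disjoint integral Lagrangian surfaces in $B^4(c)$, none a torus, has fewer than $2c^2$ members.*
- *There is $\kappa>0$ such that $B^4(c)$ contains such a family with at least $\kappa c^2$ members for all large $c$.*

**Theorem A.2** *Let $(X,\omega)$ be a closed symplectic 4-manifold with $H_1(X;\mathbb Z)=0$, $b^+=1$ and $[\omega]$ integral.*

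- *The number $r$ of members of a family of pairwise disjoint integral Lagrangian surfaces with $\chi<0$ is bounded in terms of $(X,\omega)$.*
- *If $c_1\cdot[\omega]>0$ and $r\geq1$, then $r\le 2[\omega]^2-4c_1\cdot[\omega]+1$.*
- *If $c_1\cdot[\omega]>0$, there is also a bound for families of pairwise disjoint integral Lagrangian surfaces of any types other than the torus.*

**Theorem A.3** *Let $X$ be $B^4(c)$, or a closed symplectic 4-manifold with $H_1(X;\mathbb Z)=0$ and $b^+=1$. Let $N\subset X$ be a Lagrangian surface with $\chi<0$ and $\omega(H_2(X,N))\subset\delta\mathbb Z$ for some $\delta>0$. There is an integer $R$, depending only on $(X,\omega/\delta)$, such that every symplectomorphism $\phi$ of $X$ has these properties:*

- *$\phi^n(N)\cap N\ne\emptyset$ for some $n\in\{1,\dots,R\}$.*
- *The set of $n$ with $\phi^n(N)\cap N\neq\emptyset$ has bounded gaps and lower density at least $1/R$.*

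*For the ball, $R<2c^2/\delta^2$. For the ball, and when $c_1\cdot[\omega]>0$, it is enough to assume that $N$ is not a torus in place of $\chi<0$.*

**Theorem A.4** *Let $X$ be $S^2\times S^2$, $\mathbb{CP}^2$ or a blow-up of $\mathbb{CP}^2$, with $[\omega]$ a positive multiple of $c_1$. Any two monotone Lagrangian surfaces in $X$ with $\chi<0$ intersect. In particular, no symplectomorphism displaces such a surface from itself.*

Theorem A.4 applies to the monotone surface with $\chi=-4$ that Abreu and Gadbled [AG] found in $\mathbb{CP}^2$. That surface has zero self-intersection mod 2.

The limits of these results should be stated plainly. Tori, the original case of Hind and Kerman, are not covered; Section 4d shows where the argument stops. Surfaces with a dense group of areas are not covered either. In Theorem A.1 the exponent 2 is optimal, but I make no such claim for the coefficient.

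The argument has a parallel in Taubes' study of $\mathbb R\times(S^1\times S^2)$ [T1]. He expresses the dimension of a moduli space of punctured curves through the Euler characteristic and the ends of the curve, and so confines the small moduli spaces to disks, cylinders and three-holed spheres. Here the same kind of census is taken in the cotangent bundle of a hyperbolic surface, where it shows that all of these simple curves miss a generic point. A closed curve that is forced through a point near each of $r$ Lagrangians therefore spends too much of its topology there, and the rest of it falls into many pieces. Each piece has area at least 1.

Two ingredients are borrowed. The index computation for negatively curved Lagrangians is that of Viterbo and Eliashberg [EGH, §1.7]; Beiner [B] studies the same cotangent bundles by means of embedded contact homology. Counting the pieces of a broken curve to bound areas is the method of Cieliebak and Mohnke [CM], who apply it to rational curves and one Lagrangian. The new step is to use curves of high genus and many Lagrangians at once. The number of pieces then grows quadratically with the degree, while the area grows only linearly.

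The remaining three sections are arranged as follows. Section 2 takes the census of curves in the cotangent bundle. Section 3 degenerates closed curves and proves the basic inequality, Proposition 3.4. Section 4 deduces Theorems A.1–A.4.

## 2 Curves in the cotangent bundle

Let $N$ be a closed surface with $\chi(N)<0$, orientable or not, and give it a hyperbolic metric. Fix $\epsilon>0$ and put
$$U=\{|p|\le\epsilon\}\subset T^*N,\qquad O=\{|p|<\epsilon/2\}.$$
The closed Reeb orbits on $\partial U$ correspond to the oriented closed geodesics. They are all hyperbolic, and none is contractible in $T^*N$.

A compatible almost complex structure on $T^*N$ is called *admissible* if it is cylindrical outside $O$. This means that it is invariant under the Liouville flow there, preserves the contact planes, and takes the Liouville field to the Reeb field.

In this section a *curve* is a nonconstant, finite energy pseudoholomorphic map $u$ to $T^*N$ from a connected closed Riemann surface with finitely many non-removable punctures. Write $\chi(u)$ for the Euler characteristic of the punctured domain.

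### (a) The index

The Fredholm index of $u$ is the expected dimension of the space of unparametrized curves near $u$. It is given by
$$\operatorname{ind}(u)=-\chi(u)+2c_\tau(u)+\sum_\gamma \mathrm{CZ}_\tau(\gamma). \tag{2.1}$$
The sum runs over the asymptotic orbits, $\tau$ trivializes the contact planes along them, and $c_\tau$ is the relative first Chern number [W].

**Lemma 2.1** *Every curve has $\operatorname{ind}(u)=-\chi(u)$.*

**Proof** Suppose first that $N$ is orientable. The vertical Lagrangian distribution gives a choice of $\tau$ for which $c_\tau(u)=0$ and $\mathrm{CZ}_\tau(\gamma)$ is the Morse index of the corresponding geodesic [CM, Lemma 2.1]. Closed geodesics of a hyperbolic metric have Morse index zero, so the lemma holds in this case.

Otherwise, pull back the double cover $T^*\tilde N\to T^*N$ by $u$, where $\tilde N$ is the orientation cover. This gives an unbranched, possibly disconnected double cover $\rho$ of the punctured domain, and a lift $\tilde u$ of $u\circ\rho$ to $T^*\tilde N$.

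Over an end of $u$ at $\gamma$, the map $u\circ\rho$ has either two ends at $\gamma$ or one end at $\gamma^2$. A hyperbolic orbit satisfies $\mathrm{CZ}_\tau(\gamma^2)=2\,\mathrm{CZ}_\tau(\gamma)$. Each of the three terms in (2.1) therefore doubles, and
$$2\operatorname{ind}(u)=\operatorname{ind}(u\circ\rho)=\operatorname{ind}(\tilde u)=-\chi(\tilde u)=-2\chi(u).\qquad\square$$

### (b) Curves through generic points

**Proposition 2.2** *For each $m\ge1$ there are an admissible almost complex structure and distinct points $x_1,\dots,x_m\in O$ with the following property. A curve whose image contains $j\ge1$ of these points has $-\chi\ge2j$.*

**Proof** Two standard facts are used [W, Lectures 6 and 7]. First, every curve factors through a somewhere injective curve by a proper branched covering of punctured surfaces. Second, after a generic change of the almost complex structure in $O$, every somewhere injective curve that meets $O$ is regular.

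Make such a change. By Lemma 2.1, the somewhere injective curves that meet $O$ and have $-\chi=i$ form a countable union of manifolds of dimension $i$. With $j$ marked points the dimension is $i+2j$. If $i<2j$, the image of the evaluation map to $(T^*N)^j$ thus has measure zero.

Choose distinct $x_1,\dots,x_m\in O$ so that no subtuple lies in any of these countably many images. The assertion then holds for somewhere injective curves.

A general curve $u$ is a cover of degree $d\ge1$ of a somewhere injective curve $v$ with the same image. The Riemann–Hurwitz formula gives $-\chi(u)\ge -d\,\chi(v)\ge2j$. $\square$

In particular, cylinders, three-holed spheres and one-holed tori all miss $x_1$.

## 3 Degenerations

Throughout this section $(X,\omega)$ is a closed symplectic 4-manifold with $H_1(X;\mathbb Z)=0$.

### (a) The closed curves

**Definition 3.1** Let $A\in H_2(X;\mathbb Z)$ have positive area, and let $g,k\ge0$. The triple $(A,g,k)$ is *persistent* if the following holds. For every $\omega$-compatible $J$ and every $k$ points of $X$, there is a $J$-holomorphic map in class $A$, from a connected closed nodal curve of arithmetic genus $g$, whose image contains the points.

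The next proposition is a known consequence of Seiberg–Witten theory; compare [M2, Lemma 2.2]. The derivation is recalled in order to fix the numbers.

**Proposition 3.2** *Suppose that $b^+=1$ and that $[\omega]$ is integral. Let $m\geq1$ be an integer with $m[\omega]^2+c_1\cdot[\omega]>0$, and let $A$ be Poincaré dual to $m[\omega]$. Set*
$$k=\tfrac12\big(A\cdot A+c_1(A)\big),\qquad g=\tfrac12\big(A\cdot A-c_1(A)\big)+1. \tag{3.1}$$
*Then $(A,g,k)$ is persistent.*

**Proof** Let $K$ be the canonical class. The hypothesis on $m$ says both that $k>0$ and that $K-A$ has negative area.

A class whose Seiberg–Witten invariant in the symplectic chamber is nonzero is represented by a pseudoholomorphic subvariety [T2]. So the invariant of $K-A$ vanishes. As $b_1=0$ and $k\ge 0$, the wall crossing formula [LL1] shows that the invariant of $A$ is $\pm1$.

The class $A$ pairs positively with every exceptional sphere. By [T2] and [LL2], for generic $J$ and $k$ generic points it is then represented by a disjoint union of embedded $J$-holomorphic curves through the points. The components have nonnegative self-intersection, and only tori of self-intersection zero can be multiply covered.

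When $b^+=1$, two classes with positive area and nonnegative square are orthogonal only if they are proportional and have square zero. Since $A\cdot A>0$, there is just one component, and its multiplicity is one. Its genus is $g$ by the adjunction formula. Gromov compactness extends the conclusion to all $J$ and all points. $\square$

Note that (3.1) gives
$$k-g=c_1(A)-1. \tag{3.2}$$
Persistence is unaffected by rescaling $\omega$. So, with $H$ the class of a line in $\mathbb{CP}^2(c)$, the triple
$$\big(dH,\ \tfrac12(d-1)(d-2),\ \tfrac12d(d+3)\big) \tag{3.3}$$
is persistent for each $d\ge1$. This case goes back to Gromov [Gr].

### (b) The limit

Let $N_1,\dots,N_r\subset X$ be pairwise disjoint integral Lagrangian surfaces, and let $N$ denote their union. Assume that each is either a hyperbolic surface or a flat Klein bottle. In both cases the Reeb flow is Morse–Bott and no closed geodesic is contractible.

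The union is again integral:
$$\omega\big(H_2(X,N;\mathbb Z)\big)\subset\mathbb Z. \tag{3.4}$$
Indeed, as $H_1(X)=0$, the part on $N_i$ of the boundary of a relative class is the boundary of a class in $H_2(X,N_i)$. Subtracting these classes leaves a class from $H_2(X)$. This has integer area because $N_1$ is integral.

Choose $\epsilon$ so small that the Weinstein neighborhoods $U_i\supset O_i$ of the $N_i$ are disjoint. Take a compatible almost complex structure on $X$ that agrees on each $U_i$ with an admissible one. Stretching the neck along all the $\partial U_i$ gives compatible structures $J_T$, for $T\to\infty$, that are independent of $T$ on each $O_i$.

Suppose given connected stable $J_T$-holomorphic curves of arithmetic genus $g$, in a class $A$ of positive area. They may carry marked points, whose images are required to converge to distinct points of $\bigcup O_i$. By the compactness theorem of symplectic field theory [BEHWZ, Theorem 10.3], a subsequence converges to a stable holomorphic building. (For nodal curves, treat the nodes as further marked points on the components.) See [CM, §2] for the Lagrangian setting.

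The properties of the limit that are needed are the following.

- There are a closed connected oriented surface $\Sigma$ of genus $g$ and a finite union $\Gamma\subset\Sigma$ of disjoint circles. Each component of $\Sigma-\Gamma$ carries a finite energy pseudoholomorphic map. Its target is $X-N$ for a *top* component, and $\mathbb R\times\partial U_i$ or $T^*N_i$ for a *lower* component.
- A circle in $\Gamma$ is a *node* or a *breaking circle*. At a node, the two adjacent maps have the same target and extend across the puncture with the same value. At a breaking circle, both are asymptotic to one closed Reeb orbit.
- Each marked point lies on a component with target some $T^*N_i$, and is sent to its limit point. A constant component of genus zero has at least three nodes and marked points in total.
- Each nonconstant top component defines a class in $H_2(X,N)$ of positive area. These areas sum to $\omega(A)$.

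Let $\Sigma_-$ be the closure of the union of the lower components, and call its connected components *blocks*. A block is a compact surface that lies over a single $N_i$. Its boundary is not empty, because $\Sigma$ is connected and has a top component. The boundary consists of breaking circles, each with a nonconstant top component on its other side.

**Lemma 3.3**

- *Every lower component has $\chi\le0$.*
- *Let $S_1,\dots,S_p$ be distinct blocks, $p\geq 1$, where $S_a$ has genus $g_a$ and $e_a$ boundary circles. Then*
$$\omega(A)\ \ge\ \sum_{a=1}^p(g_a+e_a-1)-g+1. \tag{3.5}$$

**Proof** A component with $\chi>0$ is a sphere with at most one puncture. Suppose that it is a lower component and nonconstant. If it has no puncture, or the puncture is a node, it gives a closed pseudoholomorphic sphere in an exact symplectic manifold. If the puncture is a breaking circle, it contracts a closed geodesic. Both are impossible.

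Suppose instead that it is constant. It then carries at most one marked point, as the marked points have distinct images. It also has at most one node, so it violates stability. This proves the first point.

For the second, let $q$ be the number of components of $\Sigma-\bigcup_aS_a$. Each of them abuts some $S_a$, and so contains a nonconstant top component. By (3.4) such a component has area at least 1. Hence
$$q\le\omega(A).$$

Now form the connected graph with a vertex for each $S_a$, a vertex for each of the $q$ complementary components, and an edge for each of the $\sum e_a$ boundary circles. The genus of $\Sigma$ is the first Betti number of this graph plus the genera of the surfaces at its vertices. Thus
$$g\ \ge\ \Big(\sum_a e_a-p-q+1\Big)+\sum_a g_a .$$
The last two displayed inequalities give (3.5). $\square$

### (c) The basic inequality

**Proposition 3.4** *Let $(A,g,k)$ be persistent. Suppose that $X$ contains $r$ pairwise disjoint integral Lagrangian surfaces with $\chi<0$, where $1\le r\le k$. Then*
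$$\omega(A)\ \ge\ 2k-2g+r+1 .$$

**Proof** There are three steps.

**Step 1** Write $k=m_1+\dots+m_r$ with every $m_i\ge1$. On $T^*N_i$, take the almost complex structure and the $m_i$ points given by Proposition 2.2. By persistence there is, for each $T$, a $J_T$-holomorphic curve through all $k$ points. Mark a preimage of each point and pass to a limit as in Section 3b.

Each marked point lies on a lower component. If this component is constant, pass through nodes along constant components until a nonconstant one is reached. This must happen, because a constant component has no breaking circles and $\Sigma$ is connected and has a top component.

In this way each of the $k$ points is assigned to a nonconstant component in some $T^*N_i$ whose image contains it.

**Step 2** Let $S_1,\dots,S_p$ be the blocks that receive at least one point, and let $k_a$ be the number that $S_a$ receives. Then $\sum k_a=k$. Moreover $p\ge r$, since every $N_i$ has a point and a block lies over only one $N_i$.

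A component that receives $j\geq1$ points has $-\chi\ge2j$ by Proposition 2.2. Deleting its nodes only increases $-\chi$. All other components of $S_a-\Gamma$ have $-\chi\ge0$ by Lemma 3.3. The Euler characteristic is additive under cutting along circles, so
$$2g_a-2+e_a=-\chi(S_a)\ge2k_a .$$
Equivalently,
$$g_a+e_a-1\ \ge\ 2k_a+1-g_a. \tag{3.6}$$

**Step 3** The $S_a$ are disjoint subsurfaces of $\Sigma$, so $\sum g_a\le g$. Summing (3.6) therefore gives
$$\sum_a(g_a+e_a-1)\ \ge\ 2k+p-g\ \ge\ 2k+r-g .$$
Insert this in (3.5). $\square$

For the triples of Proposition 3.2, the conclusion can be rewritten by means of (3.2). When $r>k$, apply Proposition 3.4 to $k$ of the surfaces. For every $r\geq1$ the outcome is
$$\min\{r,k\}\ \le\ \omega(A)-2c_1(A)+1. \tag{3.7}$$

## 4 Proofs of the theorems

### (a) Proof of Theorem A.1

For the triple in (3.3), inequality (3.7) reads
$$\min\{r,\ \tfrac12d(d+3)\}\ \le\ d(c-6)+1. \tag{4.1}$$
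Taking $d=1$ shows that $c\ge6$, and that $r=1$ if $c=6$.

If $n=c-6\ge1$, take $d=2n$. The right side of (4.1) is then $2n^2+1$, which is less than $\frac12d(d+3)=2n^2+3n$. Hence $r\le2n^2+1$, and the first point follows.

For the second point, note that a Lagrangian surface in $\mathbb R^4$ other than a torus has $\chi<0$. Its normal bundle is isomorphic to its cotangent bundle, so the vanishing of its self-intersection excludes $S^2$ and $\mathbb{RP}^2$. The Klein bottle is excluded by the theorem of Shevchishin [Sh] and Nemirovski [N].

Let $c'=\lceil c\rceil$. Then $B^4(c)$ lies in $B^4(c')$, the complement of a line in $\mathbb{CP}^2(c')$. The group $H_2(\mathbb{CP}^2,N)$ is generated by $H$ and by classes in the ball, so integral surfaces remain integral. If the family is not empty, the first point gives $c'\ge6$, hence $c>5$, and
$$r\le2(c'-6)^2+1<2(c-5)^2+1<2c^2 .$$

For the third point, start with Givental's surface with $\chi=-4$ in $\mathbb R^4$. Replacing it by the graph of a small closed 1-form changes its Liouville class by an arbitrary small element of $H^1(N;\mathbb R)$. So this class can be made rational, and a dilation then makes the surface integral.

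The resulting surface lies in an open cube of some fixed size, and its translates are integral. The ball $B^4(c)$ has radius $\sqrt{c/\pi}$. For some $\kappa>0$ and all large $c$, it contains at least $\kappa c^2$ disjoint translates of the cube. $\square$

### (b) Proof of Theorem A.2

Take $A$ as in Proposition 3.2. Inequality (3.7) becomes
$$\min\Big\{r,\ \tfrac m2\big(m[\omega]^2+c_1\cdot[\omega]\big)\Big\}\ \le\ m\big([\omega]^2-2c_1\cdot[\omega]\big)+1. \tag{4.2}$$
The second entry on the left is quadratic in $m$, while the right side is linear. For a fixed large $m$ the minimum must therefore be $r$, and (4.2) bounds $r$. This is the first point.

If $c_1\cdot[\omega]\ge1$, then $m=2$ is allowed, and
$$2[\omega]^2+c_1\cdot[\omega]>2[\omega]^2-4c_1\cdot[\omega]+1 .$$
This gives the second point.

For the third point it remains to count spheres, projective planes and Klein bottles.

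**Step 1** Disjoint Lagrangian spheres give orthogonal classes of square $-2$. Disjoint Lagrangian projective planes give orthogonal mod 2 classes of square 1. In each case the classes are linearly independent, so there are at most $b_2(X)$ surfaces of either kind.

**Step 2** Since $c_1\cdot[\omega]>0$ and $H_1(X)=0$, the manifold $X$ is $S^2\times S^2$ or a blow-up of $\mathbb{CP}^2$ [L]. Thus $H_2(X)$ has a basis $A_1,\dots,A_b$ of classes of embedded symplectic spheres with self-intersection at least $-1$. These classes have nonzero genus zero Gromov–Witten invariants [M1], so each triple $(A_j,0,0)$ is persistent.

When $c_1\cdot[\omega]>0$, a Lagrangian Klein bottle has nonzero mod 2 homology class [Sh], [N]. It therefore has odd intersection number with some $A_j$.

**Step 3** Let $N_1,\dots,N_s$ be disjoint integral Klein bottles that have odd intersection number with the same $A_j$, where $s\geq1$. Give them flat metrics and stretch the neck.

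Every $J_T$-holomorphic curve in class $A_j$ meets every $N_i$. Mark one such intersection for each $i$. The limit then has a block over each $N_i$.

These blocks have genus zero, and they have $\chi\le0$ by Lemma 3.3. So each has at least two boundary circles, and (3.5) gives $\omega(A_j)\ge s+1$. The total number of Klein bottles is thus at most $\sum_j(\omega(A_j)-1)$. $\square$

### (c) Proofs of Theorems A.3 and A.4

For Theorem A.3, divide $\omega$ by $\delta$. Then $N$ and all of its images $\phi^n(N)$ are integral, and so is $[\omega]$. Let $R$ be the largest size of a family of disjoint integral surfaces diffeomorphic to a surface allowed in the theorem. It is finite by Theorems A.1 and A.2, and for the ball it is less than $2c^2/\delta^2$.

Let $P=\{n\in\mathbb Z:\phi^n(N)\cap N\ne\emptyset\}$. This set is symmetric, and $\phi^i(N)$ meets $\phi^j(N)$ exactly when $i-j\in P$. Two of the $R+1$ surfaces $N,\phi(N),\dots,\phi^R(N)$ must meet, which proves the first point.

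Next choose a maximal set $F\subset\mathbb Z$ such that the surfaces $\phi^f(N)$, $f\in F$, are pairwise disjoint. It has at most $R$ elements, and maximality says that $\mathbb Z=F+P$. So $\mathbb Z$ is covered by at most $R$ translates of $P$. Hence $P$ has bounded gaps and lower density at least $1/R$. $\square$

For Theorem A.4, rescale so that $[\omega]=2c_1$. The Maslov class restricts to $2c_1$ on $H_2(X)$. On any monotone surface, therefore, area equals Maslov index, and the surface is integral. Also
$$2[\omega]^2-4c_1\cdot[\omega]+1=1 .$$
By the second point of Theorem A.2, no two such surfaces with $\chi<0$ are disjoint. The last assertion follows because symplectomorphisms preserve monotonicity. $\square$

### (d) The exception for tori

On a flat torus the closed geodesics come in circle families, and each end of a curve adds 1 to its index. This is the same effect as the term $\aleph$ in Taubes' index formula [T1, Proposition 4.1]. A curve with $e$ ends in $T^*T^2$ has index $-\chi+e$, so cylinders do pass through generic points.

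In place of (3.6) one gets only $g_a+e_a-1\ge k_a$. Inequality (3.5) then yields $\omega(A)\ge c_1(A)$, which for $\mathbb{CP}^2$ is the bound of Cieliebak and Mohnke and does not involve $r$. Whether a large ball contains infinitely many disjoint integral Lagrangian tori is left open.
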